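# Borell's inequality holds exactly for small subsets of the discrete cube

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Borell's Gaussian noise-stability inequality holds on the discrete cube, with no error term and no influence hypothesis, as soon as one of the two sets is small. This gives the exact dimension-free form of both the forward and the reverse small-set expansion theorems. The same argument proves Majority is Stablest with an error term of the optimal order. It also determines the exact value of $k$-player non-interactive correlation distillation for all large $k$.

## 1. Results

The cube $\{-1,1\}^n$ carries the uniform measure, and $T_\rho$ is the noise operator. Thus $\langle 1_A,T_\rho1_B\rangle=\Pr[x\in A,\ y\in B]$ for a $\rho$-correlated pair $(x,y)$.

Let $Z$ be a standard Gaussian with density $\phi$, distribution function $\Phi$ and tail $\bar\Phi=1-\Phi$. For standard Gaussians $Z_1,Z_2$ with correlation $\rho$, put
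$$J_\rho(\mu,\nu)=\Pr[Z_1>s,\ Z_2>t],\qquad \mu=\bar\Phi(s),\quad \nu=\bar\Phi(t).$$
Borell [3] proved that in Gaussian space two sets of measures $\mu,\nu$ have joint probability between $J_{-\rho}(\mu,\nu)$ and $J_\rho(\mu,\nu)$. On the cube this is false in general, as dictators show.

### Small-set expansion

Hypercontractivity gives $\langle 1_A,T_\rho1_A\rangle\le\mu^{2/(1+\rho)}$ for a set of measure $\mu$ [8, 15]. Mossel, O'Donnell, Regev, Steif and Sudakov [14] proved the companion lower bound for two sets by reverse hypercontractivity. Both bounds have the right exponent, but they differ from the value for Hamming balls by factors that are unbounded as the sets shrink. For sets exponentially small in $n$, refined exponents are studied in [9, 16, 19].

Yu [17] recently showed that the supremum of the level-one Fourier weight at small density equals its Gaussian value. This is the derivative of the one-set problem at $\rho=0$. We solve the two-set problem at every correlation.

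**Theorem 1 (exact small-set expansion).** For every $\rho\in(0,1)$ there is $\delta>0$ with the following property. Let $n\ge1$, and let $f,g:\{-1,1\}^n\to[0,1]$ have means $\mu,\nu\in(0,1)$ with $\min(\mu,\nu)\le\delta$. Then
$$J_{-r}(\mu,\nu)<\langle f,T_rg\rangle<J_r(\mu,\nu)\qquad\text{for all }0<r\le\rho .$$

By the central limit theorem, opposite and concentric Hamming balls approach the two bounds as $n\to\infty$. So the bounds are the exact infimum and supremum over all dimensions. For example, the correct replacement for $\mu^{2/(1+\rho)}$ is
$$J_\rho(\mu,\mu)\asymp\mu^{2/(1+\rho)}\bigl(\log(1/\mu)\bigr)^{-\rho/(1+\rho)}.$$
The threshold $\delta$ must depend on $\rho$, because a fixed subcube beats the Gaussian bound as $\rho\to1$.

### Majority is Stablest

Let $I_i(f)=\mathbb E|f(x)-f(x^{\oplus i})|$, which for a set is the usual influence. Let $I=\max_iI_i(f)$. Mossel, O'Donnell and Oleszkiewicz [13] proved Borell's bound on the cube with error $O_\rho(\log\log(1/I)/\log(1/I))$; see also [4]. The best previous error known to us is $O_\rho(I^{(1-\rho)/27})$, due to Eldan, Mikulincer and Raghavendra [6]. For the level-one weight alone, a sharp bound is due to Yu [18].

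**Theorem 2 (optimal Majority is Stablest).** Let $\rho\in(0,1)$. For all $f,g:\{-1,1\}^n\to[0,1]$ with means $\mu,\nu$,
$$\langle f,T_\rho g\rangle\le J_\rho(\mu,\nu)+C_\rho\min\Bigl\{\sum_iI_i(f)^4,\ \max_iI_i(f)^2\Bigr\}.$$

The order of the error is optimal for every $\rho$. Indeed, majority on $n$ bits has influences of order $n^{-1/2}$. Its Fourier weight at each level up to $n$ is at least the limiting weight, and at level one the excess has order $1/n$ [15, §5.3].

### Correlation distillation

In the problem of Mossel and O'Donnell [12], $k$ players receive independent $\rho$-correlated copies of a uniform string. Each applies a balanced Boolean function. Let $\mathcal M_k(\rho)$ be the supremum, over all string lengths and protocols, of the probability that all outputs agree.

Dictators are optimal for $k\le9$, by Javanmard, Mirrokni and Woodruff [7]. For large $k$, the best previous result known to us is $\mathcal M_k(\rho)=k^{1-1/\rho^2+o(1)}$ [14]. That paper asks whether the ratio of $\mathcal M_k(\rho)$ to the limiting value of majority tends to $1$. We show that the ratio eventually equals $1$.

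**Theorem 3 (majority is exactly optimal).** For every $\rho_*<1$ there is $C$ such that, for $0<\rho\le\rho_*$ and $k\ge C/\rho$,
$$\mathcal M_k(\rho)=2\,\mathbb E\,\Phi\Bigl(\frac{\rho Z}{\sqrt{1-\rho^2}}\Bigr)^k .$$
Majority on $n$ bits approaches this value as $n\to\infty$. No protocol on finitely many bits attains it.

The order $1/\rho$ of the threshold is optimal as $\rho\to0$. The other specific question in [14] is whether majority rules are optimal for every instance on a tree. Section 8 gives a counterexample. We do not settle the conjecture of [12] about the star at a fixed string length, and we do not estimate our constants.

### The underlying inequality

Write $f_i=\hat f(\{i\})$, $f_{ij}=\hat f(\{i,j\})$ for $i\ne j$, and $f^{(1)}=(f_1,\dots,f_n)$. Put
$$Q=Q(f)=\sum_if_i^4,\qquad p=\mu(1-\mu)\nu(1-\nu).$$
All three theorems follow from one inequality, whose error term becomes negative when $p$ is small.

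**Theorem 4.** For every $\rho\in(0,1)$ there are $M,K,\varepsilon>0$ such that, for all increasing $f,g:\{-1,1\}^n\to[0,1]$ with means $\mu,\nu$ and all $r\in[0,\rho]$,
$$\langle f,T_rg\rangle\le J_r(\mu,\nu)+r\,Q(f)\,p^M(Kp-\varepsilon).$$

To prove it, we reveal coordinates with a correlation slightly larger than $r$, and lower the correlation of the remaining coordinates to compensate. Sections 2–4 show that the Gaussian bound gains under this operation, apart from a loss of order $Q$ on a compact set of means. Section 5 shows that the same gain controls the growth of $Q$. Section 6 combines the two estimates by induction on $n$.

Induction using $J_r$ comes from De, Mossel and Neeman [4]; see also [11]. Controlling a revealing process by a level-one inequality comes from [5, 6].

Throughout, $c$ and $C$ are positive constants that may change from line to line. They never depend on $n$, $f$ or $g$.

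## 2. Level-one estimates

For a unit vector $w\in\mathbb R^n$, let $S=\sum_i w_ix_i$ and $\tau=\tau(w)=\sum_i w_i^4$. We use three standard facts (see [15]).

* **The level-one inequality.** If $f$ takes values in $[0,1]$ and has mean $\mu=\bar\Phi(s)$, then
$$|f^{(1)}|^2\le2\mu^2\log(1/\mu).\tag{1}$$
Applying this to $f$ or to $1-f$ gives $|f^{(1)}|\le C_*\phi(s)$ for an absolute constant $C_*\ge1$.
* **Hypercontractivity.** The part of a function $e$ of degree at most two has $L^2$ norm at most $3\|e\|_{4/3}$.
* **Berry–Esseen.** Since $\sum_i|w_i|^3\le\sqrt\tau$, for all $s\in\mathbb R$ and $z\ge0$,
$$\Pr[|S-s|\le z]\le C(z+\sqrt\tau).\tag{2}$$

For $f$ with values in $[0,1]$ and mean $\bar\Phi(s)$, define
$$\Delta(f,w)=\mathbb E\bigl[\,|f-1_{S>s}|\,|S-s|\,\bigr],\qquad d(f)=\min\Bigl\{1,\ \min_{|w|=1}\bigl(\tau(w)+\Delta(f,w)\bigr)\Bigr\}.$$
Thus $d(f)$ measures how far $f$ is from a halfspace with small weights.

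The next lemma is a quantitative relative of the comparisons in [17, 18]. The treatment of large frequencies is in the spirit of Klartag and Sodin [10].

**Lemma 5.** For every $\Lambda\ge1$ there are $C,c,s_0>0$ with the following property. Let $f$ take values in $[0,1]$ and have mean $\bar\Phi(s)$. Put $h=\max(1,|s|)$, and let $w$ be a unit vector with $h\|w\|_\infty\le\Lambda$. Then:

(a) $\langle f^{(1)},w\rangle\le\phi(s)(1+C\tau)-\Delta(f,w)$.

(b) If $|s|\ge s_0$, then $\langle f^{(1)},w\rangle\le\phi(s)(1-cs^2\tau)$.

*Proof.* Replacing $f(x)$ by $1-f(-x)$ if necessary, assume $s\ge0$. Let
$$G(s)=\mathbb E(Z-s)_+=\phi(s)-s\bar\Phi(s)\asymp\phi(s)/h^2.$$
We first prove
$$\mathbb E(S-s)_+\le G(s)\exp\bigl((Ch^3-ch^4)\tau\bigr).\tag{3}$$

Let $m(z)=\prod_j\cosh(w_jz)$, $\zeta=h+i\xi$, and
$$D(\xi)=m(\zeta)/m(h)-e^{ih\xi-\xi^2/2}.$$
The inversion formula $y_+=\frac1{2\pi}\int_{\mathbb R} e^{\zeta y}\zeta^{-2}\,d\xi$ gives
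$$\left|\frac{\mathbb E(S-s)_+}{m(h)}-\frac{G(s)}{e^{h^2/2}}\right|\le\frac{e^{-sh}}{2\pi}\int_{\mathbb R}\frac{|D(\xi)|}{h^2+\xi^2}\,d\xi.\tag{4}$$
Put $N(\xi)=(\sum_j\sin^2 w_j\xi)^{1/2}$ and $T=\tau^{-1/2}$. Since $|\cosh(a+ib)|^2=\cosh^2a-\sin^2b$,
$$|m(\zeta)|/m(h)\le e^{-cN(\xi)^2}.$$
Also $N(\xi)^2\ge\xi^2-\tau\xi^4/3\ge\frac23\xi^2$ for $|\xi|\le T$.

*Small frequencies.* For $|\xi|\le T$ we claim that
$$|D(\xi)|\le C\tau h^3(1+|\xi|)^4e^{-c\xi^2}.$$
If $|\xi|\ge\tau^{-1/4}$, this follows from $|D(\xi)|\le2e^{-c\xi^2}$. Otherwise each $w_j\zeta$ lies in the strip $|\operatorname{Im}z|\le1$, where the derivative of $\log\cosh z-z^2/2$ is $O(|z|^3)$. The logarithms of the two terms of $D$ then differ by at most $C\tau|\xi|(h+|\xi|)^3$. The claim follows from $|e^a-e^b|\le|a-b|\max(|e^a|,|e^b|)$.

*Large frequencies.* On any closed interval of length $T$, let $\xi_0$ minimize $N$. For $\xi$ in that interval,
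$$\sqrt{2/3}\,|\xi-\xi_0|\le N(\xi-\xi_0)\le N(\xi)+N(\xi_0)\le2N(\xi).$$
So the integral of $|D|$ over the interval is at most $C$. Hence
$$\int_{|\xi|>T}|D(\xi)|\,\xi^{-2}\,d\xi\le C\sum_{j\ge1}(jT)^{-2}\le C\tau.$$

The integral in (4) is therefore at most $Ch\tau$. We also have $e^{h^2/2-sh}\le Ch^2G(s)$, and $m(h)\le e^{h^2/2-ch^4\tau}$ because $h|w_j|\le\Lambda$. This proves (3).

For (a), use the identity
$$\langle f^{(1)},w\rangle=\mathbb E[fS]=s\bar\Phi(s)+\mathbb E(S-s)_+-\Delta(f,w)$$
together with (3) and the fact that $Ch^3-ch^4$ is bounded above.

For (b), let $\theta=s-c's^3\tau$. Since $s^2\tau\le\Lambda^2$, we have $\theta\ge s/2$ for small $c'$. On $[s/2,s]$ we have $-G'/G\le Cs$. For large $s$ and small $c'$, applying (3) at $\theta$ gives
$$\mathbb E(S-\theta)_+\le G(s)\,e^{Cc's^4\tau-cs^4\tau}\le G(s).$$
Hence $\mathbb E[fS]\le\theta\bar\Phi(s)+G(s)=\phi(s)-c's^3\tau\bar\Phi(s)$, which gives (b). ∎

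## 3. A two-point inequality

Fix $\rho\in(0,1)$ until the end of Section 6. Constants may depend on $\rho$, and are uniform in $r\in[0,\rho]$.

Let $\phi_r=\phi_r(s,t)$ be the density of two standard Gaussians with correlation $r$. Differentiation gives
$$\partial_rJ_r=\phi_r,\quad \partial_\mu^2J_r=-\frac{r\phi_r}{\phi(s)^2},\quad\partial_\nu^2J_r=-\frac{r\phi_r}{\phi(t)^2},\quad\partial_\mu\partial_\nu J_r=\frac{\phi_r}{\phi(s)\phi(t)}.\tag{5}$$
Write $\mathbb E_r$ for expectation over two uniform signs $x,y$ with correlation $r$. Call $\alpha,\beta$ *admissible* if $0\le\alpha\le\min(\mu,1-\mu)$ and $0\le\beta\le\min(\nu,1-\nu)$. For such $\alpha,\beta$, define
$$\mathrm{Err}(\alpha,\beta)=\mathbb E_{r+\kappa}J_r(\mu+\alpha x,\nu+\beta y)-J_r(\mu,\nu)-\kappa\,\frac{\alpha\beta\,\phi_r}{\phi(s)\phi(t)} .$$

**Lemma 6.** There are $\kappa\in(0,1-\rho]$ and $L_0\ge1$ such that, for all $r\in[0,\rho]$ and admissible $\alpha,\beta$:

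(a) If $\max(|s|,|t|)\ge L_0$, then $\mathrm{Err}(\alpha,\beta)\le0$.

(b) For every $L_1$, if $\max(|s|,|t|)\le L_1$, then $\mathrm{Err}(\alpha,\beta)\le C(L_1)\,\alpha^4$.

*Proof.* At $r=0$ the error is zero, so assume $r>0$.

**Step 1: rescaling.** For a scale $L\ge1$, put
$$\epsilon=L^{-2},\quad\sigma=\frac sL,\quad\sigma'=\frac tL,\quad u=\frac{\sigma-r\sigma'}{1-r^2},\quad v=\frac{\sigma'-r\sigma}{1-r^2},\quad A=\frac{L\alpha}{\phi(s)},\quad B=\frac{L\beta}{\phi(t)}.$$
Then $u+rv=\sigma$ and $v+ru=\sigma'$. Moving $(s,t)$ to $(s-X/L,\ t-Y/L)$ multiplies $\phi(s)$, $\phi(t)$ and $\phi_r(s,t)$ respectively by
$$\omega_1=e^{\sigma X-\epsilon X^2/2},\qquad\omega_2=e^{\sigma'Y-\epsilon Y^2/2},\qquad\omega=\exp\Bigl(uX+vY-\epsilon\frac{X^2-2rXY+Y^2}{2(1-r^2)}\Bigr).$$
We have $\omega/(\omega_1\omega_2)=e^{rV}$, where
$$V=-vX-uY-\epsilon\frac{rX^2-2XY+rY^2}{2(1-r^2)}.$$
Regard all these as functions of $a=\int_0^X\omega_1$ and $b=\int_0^Y\omega_2$. By (5), the function
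$$j(a,b)=\frac{L^2}{\phi_r(s,t)}\,J_r\Bigl(\mu+\frac{a\phi(s)}L,\ \nu+\frac{b\phi(t)}L\Bigr)$$
satisfies
$$j_{aa}=-r\omega/\omega_1^2,\qquad j_{bb}=-r\omega/\omega_2^2,\qquad j_{ab}=e^{rV}.\tag{6}$$

Let $\mathcal E=L^2\,\mathrm{Err}/(r\phi_r)$. The identity $\mathbb E_{r+\kappa}F=\mathbb E_0F+(r+\kappa)\mathbb E_0[xyF]$ and Taylor's formula give
$$\begin{aligned}\mathcal E(A,B)={}&-\frac12\int_{-A}^A(A-|a|)\frac{\omega}{\omega_1^2}(a,0)\,da-\frac12\,\mathbb E_x\int_{-B}^B(B-|b|)\frac{\omega}{\omega_2^2}(Ax,b)\,db\\&+\frac14\int_{-A}^A\int_{-B}^B\Bigl(e^{rV}+\kappa\frac{e^{rV}-1}r\Bigr)\,db\,da .\end{aligned}\tag{7}$$
Near $A=B=0$, the function $\mathcal E$ extends smoothly in $(A,B)$ and in all the parameters, including at $r=0$ and $\epsilon=0$. To see this, rescale the integrals to $[-1,1]$. It is even under $(A,B)\mapsto(-A,-B)$. For every value of the parameters, its quadratic Taylor polynomial is
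$$-\tfrac12(A-B)^2.\tag{8}$$
When $X$ is bounded, the last integrand of (7), written in the variables $(X,Y)$, has absolute value at most
$$C(1+Y^2)(\omega+\omega_1\omega_2).\tag{9}$$

**Step 2: the limiting inequality.** To prove (a), we may exchange the two variables and complement both means. So assume $t\ge|s|$, and take $L=t$. Then $\sigma'=1$, $|\sigma|\le1$, both $u$ and $v$ are bounded, and $v\ge1/2$.

Let $\mathcal E_0$ be the expression (7) at $\epsilon=\kappa=0$. It is defined for $|\sigma|A<1$ and $B<1$. The inequality $\mathcal E_0\le0$ is the two-point form of forward or reverse hypercontractivity [1, 2], according to the parameters. We need a strict version that is uniform in the parameters. We assume $r\sigma u\ne0$; our estimates extend to the other cases by continuity.

At $\epsilon=0$, the function $\omega/(uv)$ has the second derivatives (6). Substitute $A=\tanh(\sigma\xi)/\sigma$ and $B=\tanh\zeta$, with $\xi,\zeta\ge0$. Then
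$$\mathcal E_0=\frac{P-1}{ruv},\qquad P=\mathbb E_r\bigl[(1+\sigma Ax)^{u/\sigma}(1+By)^v\bigr]=\frac{\mathbb E_re^{u\xi x+v\zeta y}}{(\cosh\sigma\xi)^{u/\sigma}(\cosh\zeta)^v}.$$
Define
$$\psi_q(z)=\frac{\operatorname{artanh}(r\tanh qz)}{rq}=\int_0^z\frac{dz'}{1+(1-r^2)\sinh^2qz'} .$$
The addition formula for $\tanh$ gives
$$\begin{aligned}\partial_\xi\mathcal E_0&=\frac P{rv}\bigl[\tanh(u\xi+rv\psi_v(\zeta))-\tanh(u\xi+rv\xi)\bigr]=m_1\,(\psi_v(\zeta)-\xi),\\ \partial_\zeta\mathcal E_0&=\frac P{ru}\bigl[\tanh(v\zeta+ru\psi_u(\xi))-\tanh(v\zeta+ru\zeta)\bigr]=m_2\,(\psi_u(\xi)-\zeta).\end{aligned}$$
Here each $m_i>0$ is $P$ times an intermediate value of $\operatorname{sech}^2$.

Since $v\ge1/2$, there is $R=R(\rho)\ge1$ with $\psi_v\le R$. Restrict to $\xi\le R+1$. The terms with $y=1$ show that $P\ge c$. Hence $m_1\ge c$ for all $\zeta$, and $m_2\ge c$ for $\zeta\le1$.

We have $0\le\psi_q(z)\le z$ for all $q$, and $\zeta-\psi_v(\zeta)\ge c\zeta^3$ for $\zeta\le1$. Integrate first along the curve $\xi=\psi_v(\zeta)$, starting at the origin, and then in $\xi$. This gives
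$$\mathcal E_0\le-c\min(\zeta,1)^4-c\,(\xi-\psi_v(\zeta))^2.$$
Let $A_1<A_2$ correspond to $\xi=R$ and $\xi=R+1$. Note that $A\le\xi$, $B\le\min(\zeta,1)$ and $\psi_v(\zeta)\le R\min(\zeta,1)$. Together with the formula for $\partial_\xi\mathcal E_0$, this shows that for $A\le A_2$ and $B<1$,
$$\mathcal E_0(A,B)\le-c(A+B)^4,\qquad\mathcal E_0(A_2,B)\le\mathcal E_0(A_1,B)-c.\tag{10}$$

**Step 3: perturbation.** For small $\epsilon$, the function $X(a)$ is defined and uniformly bounded on $[-A_2,A_2]$. In particular $A_2$ is admissible. Every admissible $B$ satisfies $B\le\int_{-\infty}^0\omega_2<1$. We claim that, as $(\epsilon,\kappa)\to0$,
$$|\mathcal E-\mathcal E_0|\le o(1)\,(A+B)^4,\tag{11}$$
uniformly in $r$, $\sigma$, $A\le A_2$ and admissible $B$.

In a fixed neighbourhood of the origin, (11) follows from smoothness, evenness and (8). Outside that neighbourhood, it is enough to show that $\mathcal E\to\mathcal E_0$ uniformly.

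Fix $\eta\in(0,1)$. The integrands in (7) converge uniformly on $b\ge-1+\eta$. On the remaining range we have $Y\le\log\eta$ and
$$B-|b|\le\int_{-\infty}^Y\omega_2\le\omega_2(Y),\qquad db=\omega_2\,dY,\qquad \omega+\omega_1\omega_2\le Ce^{Y/2}.$$
By these bounds and (9), that range contributes at most
$$C\int_{-\infty}^{\log\eta}(1+Y^2)e^{Y/2}\,dY$$
to either $\mathcal E$ or $\mathcal E_0$. This tends to zero with $\eta$, which proves (11).

Now fix $\kappa$ small and $L_0$ large. By (10) and (11), for $L\ge L_0$ we have $\mathcal E(A,B)\le0$ when $A\le A_2$, and $\mathcal E(A_2,B)<\mathcal E(A_1,B)$. By (5), $\mathcal E$ is concave in $A$. So $\mathcal E(A,B)\le\mathcal E(A_2,B)\le0$ for all admissible $A>A_2$ as well. This proves (a).

**Step 4: bounded thresholds.** For (b), take $L=1$. The parameters now range over a compact set. By (8) and evenness, there is $\eta>0$ such that for $A,B\le\eta$,
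$$\mathcal E\le-\tfrac12(A-B)^2+C(A-B)^4+CA^4\le CA^4.$$
If $A\le\eta\le B$, the middle term of (7) is at most $-c$. The last term is at most $CA$, by (9) and Gaussian decay in $Y$. So $\mathcal E\le0$ when $B\ge\eta$ and $A\le\eta'$, for some $\eta'\in(0,\eta]$. Finally, if $A\ge\eta'$, then $\mathrm{Err}\le1\le C\alpha^4$. ∎

## 4. Revealing a coordinate

Fix $\kappa$ as in Lemma 6. Let $U_r(f,g)$ be a functional defined on cubes of all dimensions. Set
$$\mathcal AU_r(f,g)=\sum_{i=1}^n\Bigl(\mathbb E_{r+\kappa}U_r(f^{i\to x},g^{i\to y})-U_r(f,g)\Bigr),\qquad\mathcal L=\kappa\,\partial_r-\mathcal A.$$
Here $f^{i\to x}$ is the function of $n-1$ variables obtained by fixing coordinate $i$ to $x$.

Consider $\langle f,T_rg\rangle=\sum_Er^{|E|}\hat f(E)\hat g(E)$, the sum being over $E\subseteq[n]$. For this functional, the $i$th term of $\mathcal A$ is $\kappa\sum_{E\ni i}r^{|E|-1}\hat f(E)\hat g(E)$. Therefore
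$$\mathcal L\langle f,T_rg\rangle=0.\tag{12}$$

Through Section 6, $f$ and $g$ are increasing and $[0,1]$-valued, with means $\mu=\bar\Phi(s)$ and $\nu=\bar\Phi(t)$. Unless stated otherwise, $n\ge1$ and $p>0$. We write $d=d(f)$ and $M=1+\lceil1/(1-\rho)\rceil$. Note that $p\le1/16$, and that every pair $(f_i,g_i)$ is admissible.

**Proposition 7.** There are $c_0,C_0>0$ such that
$$\mathcal LJ_r(\mu,\nu)\ge c_0\,p^{M-1}d-C_0\,p^{M+1}Q.$$

*Proof.* By (5),
$$\mathcal LJ_r=\kappa\phi_r\,(1-\Theta)-\sum_i\mathrm{Err}(f_i,g_i),\qquad\Theta=\frac{\langle f^{(1)},g^{(1)}\rangle}{\phi(s)\phi(t)}.$$
Let $L=\max(|s|,|t|)$. We claim that, for a large constant $L_1\ge L_0$,
$$1-\Theta\ge d/2-CQ\,1_{L\le L_1}.\tag{13}$$
This is clear if $\Theta\le1/2$. Otherwise the level-one inequality gives
$$|f^{(1)}|\ge\phi(s)/(2C_*),\qquad|g^{(1)}|\ge\phi(t)/(2C_*).$$
If $w$ is the unit vector in the direction of either $f^{(1)}$ or $g^{(1)}$, then
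$$\Theta=\frac{\langle f^{(1)},w\rangle}{\phi(s)}\cdot\frac{\langle g^{(1)},w\rangle}{\phi(t)},$$
and both factors are nonnegative.

Suppose $L>L_1$. Take $w$ from the function whose threshold has absolute value $L$. Its level-one coefficients are at most $\bar\Phi(L)\le\phi(L)/L$, so $L\|w\|_\infty\le2C_*$. Lemma 5 therefore applies to both functions, with absolute constants. Using part (a) for both factors gives
$$\Theta\le1+C\tau-\Delta(f,w).$$
Using part (b) for the chosen function and part (a) for the other gives
$$\Theta\le1+(C-cL^2)\tau.$$
For $L_1$ large, the average of these bounds is at most $1-(\tau+\Delta(f,w))/2\le1-d/2$.

Suppose $L\le L_1$. Take $w=f^{(1)}/|f^{(1)}|$, so that $\tau\le CQ$. Lemma 5(a) with $\Lambda=L_1$ gives
$$\Theta\le1+C\tau-\Delta(f,w)\le1-d+CQ.$$
This proves (13).

By Lemma 6, $\sum_i\mathrm{Err}(f_i,g_i)\le CQ\,1_{L\le L_1}$. Moreover $1_{L\le L_1}\le Cp^{M+1}$. Finally, $\phi_r\le C$, and since $p\le e^{-(s^2+t^2)/2}$,
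$$2\pi\phi_r\ge\exp\Bigl(-\frac{s^2+t^2}{2(1-\rho)}\Bigr)\ge p^{M-1}.$$
Combining these bounds proves the proposition. ∎

## 5. The growth of the influences

Put $F_i=(\sum_{j\ne i}f_{ij}^2)^{1/2}$ and $H=\sum_if_i^2F_i^2$. The quantity $H$ governs the change in $Q$ under restrictions. The level-one inequality bounds $H$ by $Q$ only up to logarithms of the influences. The next lemma removes these logarithms at the cost of a small multiple of $d$.

**Lemma 8.** We have $Q\le Cd$. For every $0<\gamma\le\mu(1-\mu)$,
$$H\le C\bigl(Q\log(1/\gamma)+\gamma d\bigr).$$

*Proof.* We first show
$$Q\le Cd,\qquad H\le C(1+s^2)(Q+d^{3/2}).\tag{14}$$
Since $Q,H\le1$, we may assume that $d$ is below a small absolute constant. Choose $w$ with $\tau+\Delta(f,w)=d$.

Let $W$ have density proportional to $(\sin(z/4)/z)^4$. It is symmetric and has finite variance, and its characteristic function $\chi$ is supported in $[-1,1]$. Define a smoothed halfspace and its error by
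$$\ell(x)=\Pr\nolimits_W[S(x)+\sqrt\tau\,W>s],\qquad e=f-\ell.$$
By (2),
$$\mathbb E|\ell-1_{S>s}|\le C\sqrt\tau,\qquad \mathbb E|f-1_{S>s}|\le\Pr[|S-s|\le\sqrt d\,]+\frac{\Delta(f,w)}{\sqrt d}\le C\sqrt d.$$
Since $|e|\le1$, it follows that $\|e\|_{4/3}\le Cd^{3/8}$. By hypercontractivity, the Fourier coefficients of $e$ of degree at most two have $\ell^2$ norm at most $Cd^{3/8}$.

For a set $E$ of one or two coordinates, Fourier inversion gives
$$\hat\ell(E)=\Bigl(\prod_{j\in E}w_j\Bigr)\frac1{2\pi}\int e^{-i\xi s}(i\xi)^{|E|-1}\Pi(\xi)\,d\xi,$$
where
$$\Pi(\xi)=\chi(\sqrt\tau\xi)\prod_{j\in E}\frac{\sin w_j\xi}{w_j\xi}\prod_{j\notin E}\cos w_j\xi .$$
On the support of $\Pi$ we have $\sum_{j\notin E}\sin^2w_j\xi\ge(\frac23-2\sqrt\tau)\xi^2\ge\xi^2/2$. Hence $|\Pi(\xi)|\le e^{-\xi^2/4}$. Comparing the factors one at a time with those of $\prod_je^{-w_j^2\xi^2/2}$ also gives
$$|\Pi(\xi)-e^{-\xi^2/2}|\le C\sqrt\tau(\xi^2+\xi^4).$$
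Taking a geometric mean, this difference is at most $C\tau^{1/4}(1+\xi^2)e^{-\xi^2/8}$. Therefore
$$\ell_i=w_i\bigl(\phi(s)+O(\tau^{1/4})\bigr),\qquad\ell_{ij}=w_iw_j\bigl(s\phi(s)+O(\tau^{1/4})\bigr).$$
The triangle inequality now yields
$$\bigl|Q^{1/4}-\phi(s)\tau^{1/4}\bigr|\le Cd^{3/8},\qquad\Bigl(\sum_iF_i^4\Bigr)^{1/4}\le|s|\phi(s)\tau^{1/4}+Cd^{3/8}.$$
The first bound gives $Q\le Cd$. The two together give
$$H\le Q^{1/2}\Bigl(\sum_iF_i^4\Bigr)^{1/2}\le C(1+s^2)(Q+Q^{1/2}d^{3/4}),$$
which proves (14).

Since $1+s^2\le C\log(1/\gamma)$, the lemma follows from (14) when $d\le\gamma^4$.

Suppose $d>\gamma^4$. Because $f$ is increasing, the function $(f^{i\to1}-f^{i\to-1})/2$ takes values in $[0,1]$. Its mean is $f_i$ and its level-one coefficients are the $f_{ij}$. So (1) gives $F_i^2\le2f_i^2\log(1/f_i)$. Splitting the sum at $f_i=\gamma^5$,
$$H\le10\,Q\log(1/\gamma)+2\sum_{f_i<\gamma^5}f_i^3\le10\,Q\log(1/\gamma)+2\gamma d.\qquad∎$$

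**Proposition 9.** There is $C_1$ such that, for $m\in\{M,M+1\}$ and all $\eta\in(0,1]$,
$$|\mathcal A(p^mQ)|\le C_1\,p^m\Bigl(Q\log\frac1{p\eta}+\eta d\Bigr).$$

*Proof.* Let $p'$ and $Q'$ be the values after coordinate $j$ is fixed to $(x,y)$. Put
$$\theta_j=\frac{f_j}{\mu(1-\mu)}+\frac{g_j}{\nu(1-\nu)}\le4,\qquad H_j=\sum_{i\ne j}f_i^2f_{ij}^2 .$$
Expanding the product
$$R_j:=\Bigl(\frac{p'}p\Bigr)^m=\Bigl[\Bigl(1+\frac{f_jx}\mu\Bigr)\Bigl(1-\frac{f_jx}{1-\mu}\Bigr)\Bigl(1+\frac{g_jy}\nu\Bigr)\Bigl(1-\frac{g_jy}{1-\nu}\Bigr)\Bigr]^m$$
shows that $|R_j-1|\le C\theta_j$ and $|\mathbb ER_j-1|\le C\theta_j^2$.

Monotonicity gives $|f_{ij}|\le f_i$. Hence
$$Q'=\sum_{i\ne j}(f_i+xf_{ij})^4=Q+4x\sum_{i\ne j}f_i^3f_{ij}+O(f_j^4+H_j).$$
By Cauchy–Schwarz, $|\sum_{i\ne j} f_i^3f_{ij}|\le\sqrt{QH_j}$. Since $\mathbb Ex=0$,
$$|\mathbb E[R_jQ']-Q|\le C\bigl(\theta_j^2Q+\theta_j\sqrt{QH_j}+f_j^4+H_j\bigr)\le C(\theta_j^2Q+f_j^4+H_j).$$
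Now sum over $j$. We have $\sum_jH_j=H$, and $\sum_j\theta_j^2\le C\log(1/p)$ by (1). Lemma 8 with $\gamma=p\eta$ completes the proof. ∎

## 6. Proof of Theorem 4

Define
$$U_r=J_r(\mu,\nu)+rK(r)\,p^{M+1}Q-\varepsilon r\,p^MQ,\qquad K(r)=K_0^{\exp(4C_1r/\kappa)},$$
with $K_0\ge2$. Thus $\kappa K'=4C_1K\log K$. We claim that $\mathcal LU_r\ge0$ if $\varepsilon$ is small and $K_0$ is large.

For the negative term, use Proposition 9 with $\eta=1$, and $Q\le Cd$. For small $\varepsilon$,
$$|\mathcal L(\varepsilon rp^MQ)|\le C\varepsilon\,p^M\log(1/p)\,d\le\tfrac12c_0\,p^{M-1}d.$$

For the positive term, take $\eta=K^{-2}$, where $K=K(r)$. Then
$$\log\frac1{p\eta}=4\log K+\log\frac1{K^2p}\le4\log K+\frac1{K^2p}.$$
So Proposition 9 and $Q\le Cd$ give
$$K\,|\mathcal A(p^{M+1}Q)|\le4C_1K\log K\cdot p^{M+1}Q+CK^{-1}p^Md .$$
The first term on the right is cancelled by $\kappa K'$. For large $K_0$, therefore,
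$$\mathcal L(rKp^{M+1}Q)\ge\kappa Kp^{M+1}Q-CK^{-1}p^Md\ge C_0\,p^{M+1}Q-\tfrac12c_0\,p^{M-1}d.$$
Adding Proposition 7 proves the claim.

Let $D_r=U_r-\langle f,T_rg\rangle$. We show by induction on $n$ that $D_r\ge0$ for all increasing $f,g$ and all $r\in[0,\rho]$.

If $p=0$, one of the functions is identically $0$ or $1$, and $D_r=0$. If $n=0$, then $D_r=J_r(\mu,\nu)-\mu\nu\ge0$.

In all other cases, the claim and (12) give $\kappa\,\partial_rD_r\ge\mathcal AD_r$. Restrictions of increasing functions are increasing, so the induction hypothesis gives $\mathcal AD_r\ge-nD_r$. Thus $e^{nr/\kappa}D_r$ is nondecreasing in $r$. Since $D_0=0$, we get $D_r\ge0$.

Theorem 4 follows with $K=K(\rho)$. ∎

## 7. Proofs of Theorems 1–3

We use the standard monotone rearrangement. Sorting along coordinate $i$ puts the two values of a function on each edge in direction $i$ into increasing order. If $f=a+x_ib$, with $a$ and $b$ independent of $x_i$, sorting replaces $b$ by $|b|$. If also $g=a'+x_ib'$, then
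$$\langle f,T_rg\rangle=\langle a,T_ra'\rangle+r\langle b,T_rb'\rangle.$$
So sorting both functions does not decrease $\langle f,T_rg\rangle$.

Sorting a pair of numbers preserves the coordinatewise order and contracts $\ell^1$ distance. It therefore preserves monotonicity in the other coordinates and increases no influence. After sorting along every coordinate, we obtain increasing functions $f^*,g^*$ with the original means, and
$$\langle f,T_rg\rangle\le\langle f^*,T_rg^*\rangle,\qquad 2f_i^*=I_i(f^*)\le I_i(f).$$
The function $f^*$ depends only on $f$.

**Proof of Theorem 1.** Take $\delta=\varepsilon/(2K)$, so that $Kp-\varepsilon<0$. If $Q(f^*)>0$, Theorem 4 gives the strict upper bound. If $Q(f^*)=0$, then $f^*$ is constant, and $\langle f^*,T_rg^*\rangle=\mu\nu<J_r(\mu,\nu)$.

This argument uses only $p\le\delta$, so it also applies to the pair $(1-f,g)$. That gives the lower bound, because $\nu-J_r(1-\mu,\nu)=J_{-r}(\mu,\nu)$. ∎

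**Proof of Theorem 2.** Apply Theorem 4 to $f^*,g^*$. We have $Q(f^*)\le\sum_iI_i(f)^4$. By Parseval's identity, also $Q(f^*)\le\max_i(f_i^*)^2\le\max_iI_i(f)^2$. ∎

**Proof of Theorem 3.** Constants now depend only on $\rho_*$. Let
$$\vartheta(z)=\Phi\bigl(\rho z/\sqrt{1-\rho^2}\bigr),\qquad V=\vartheta(Z).$$
By the central limit theorem, the success probability of majority tends to $2\,\mathbb EV^k$ (see [14]). By Hölder's inequality, applied separately to the two possible outputs, it remains to show that
$$\mathbb E(T_\rho f)^k<\mathbb EV^k$$
for every balanced $f:\{-1,1\}^n\to\{0,1\}$.

Put $Q=Q(f^*)\in(0,1]$. Note that $J_\rho(\frac12,\bar\Phi(t))=\mathbb E[V;Z>t]$. By Theorem 4, there is a constant $t_0\ge0$ such that every $[0,1]$-valued $g$ of mean $\bar\Phi(t)$ satisfies
$$\langle g,T_\rho f\rangle\le\mathbb E[V;Z>t]+\begin{cases}C\rho Q&\text{for all }t,\\-c\rho Q\,\bar\Phi(t)^M&\text{for }t\ge t_0.\end{cases}\tag{15}$$

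For $a\in[0,1]$, let
$$D(a)=\mathbb E(T_\rho f-a)_+-\mathbb E(V-a)_+ .$$
Take $g=1_{T_\rho f>a}$, with mean $\bar\Phi(t)$, allowing $t=\pm\infty$. Then
$$\mathbb E(T_\rho f-a)_+=\langle g,T_\rho f\rangle-a\bar\Phi(t),\qquad\mathbb E[V-a;Z>t]\le\mathbb E(V-a)_+.$$
So (15) gives $D(a)\le C\rho Q$ for all $a$.

Put $a_1=\vartheta(t_0+1)$ and $a_2=\vartheta(t_0+2)$. If $a\ge a_1$, then $t\ge t_0$. Otherwise, scale $g$ down to have mean $\bar\Phi(t_0)$. Then (15) and the concavity of $\vartheta$ on $[0,\infty)$ give the contradiction
$$a<\mathbb E[V\mid Z>t_0]\le\vartheta\bigl(\mathbb E[Z\mid Z>t_0]\bigr)\le a_1 .$$
Hence $D(a)\le0$ for $a\ge a_1$.

For $a\in[a_1,a_2]$ we have the stronger bound $D(a)\le-c\rho Q$. If $t\le t_0+4$, this follows from (15). If $t>t_0+4$, then
$$D(a)\le-\mathbb E[V-a;\ t_0+3<Z<t_0+4]\le-c\rho,$$
because $\vartheta'\ge c\rho$ on $[0,t_0+4]$.

Combining the three bounds on $D$,
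$$\mathbb E(T_\rho f)^k-\mathbb EV^k=\int_0^1k(k-1)a^{k-2}D(a)\,da\le k\rho Q\bigl(Ca_1^{k-1}-c\,a_2^{k-1}\bigr).$$
Since $a_2/a_1\ge1+c\rho$, the right side is negative once $k\ge C'/\rho$. ∎

*Remark.* To see that the order $1/\rho$ is needed, let $\rho\le1/2$ and $2\le k\le1/\rho$. Then $(2V-1)^2\le\frac8{3\pi}\rho^2Z^2$, and the binomial expansion gives
$$2^k\,\mathbb EV^k\le1+\binom k2\rho^2\Bigl(\frac8{3\pi}+O(k^2\rho^2)\Bigr).$$
For dictators the corresponding quantity is at least $1+\binom k2\rho^2$. Since $8<3\pi$, dictators do better when $k\rho$ is below a small constant.

## 8. Majority rules are not always optimal on trees

In the tree model of [14], a uniform string is broadcast along a tree whose edges are independent channels of correlation $\rho$. Players sit at some of the vertices and apply balanced functions. The first open question in [14] asks whether every instance has an optimal protocol in which each player uses a majority rule.

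**Proposition 10.** There is an instance with $n=5$ and $\rho=1/2$ in which every optimal protocol has a player using $\operatorname{sgn}(3x_1+x_2+x_3+x_4+x_5)$, up to permuting and negating coordinates.

This function depends on all five bits and has unequal influences, so it is not a majority rule.

*Proof.* Take a player $v$. Join $v$ by a path of length $l$ to one of two adjacent players. Join $v$ by another path, of length $l+1$, to the centre of a star with $k$ players at its leaves. There are no other players.

We use two results of [12]. For a pair of players, the only optimal protocols use a common signed dictator. For a star with $n=5$ and $k$ large, the only optimal protocols use a common majority of all five bits, up to negating coordinates.

Under the majority protocol, let $m$ be the mean of one bit at the centre, conditioned on all leaves outputting $1$. Since $T_\rho\mathrm{Maj}_5$ has its unique maximum at $(1,\dots,1)$, we have $m\to1$ as $k\to\infty$. Fix a large $k$ with $m>2/3$.

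Let $P_1$ and $P_2$ be the agreement probabilities of the pair and of the star. Two balanced players agree on $1$ and on $-1$ with equal probability. So, as $l\to\infty$, the success probability of a protocol tends to $P_1P_2/4$. There are finitely many protocols, so for large $l$ an optimal one maximizes both $P_1$ and $P_2$. After relabelling, the star uses $\mathrm{Maj}_5$ and the pair uses $\eta x_1$, with $\eta=\pm1$.

Given the string $x$ at $v$, the two groups are independent. They unanimously output $z\in\{-1,1\}$ with respective probabilities
$$\tfrac12P_1\bigl(1+z\eta\rho^lx_1\bigr)\qquad\text{and}\qquad\tfrac12P_2\Bigl(1+zm\rho^{l+1}\sum_ix_i+O(\rho^{2l})\Bigr).$$
If $v$ uses $f_v$, the success probability is therefore
$$\frac{P_1P_2}4\Bigl(1+\rho^{l+1}\,\mathbb E\Bigl[f_v(x)\Bigl(2\eta x_1+m\sum_ix_i\Bigr)\Bigr]+O(\rho^{2l})\Bigr).$$
For large $l$, an optimal protocol must maximize the expectation in this formula. Its maximum over $f_v$ is
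$$\mathbb E\max\bigl(|2\eta+m|,\ m|x_2+\dots+x_5|\bigr),$$
which is strictly larger for $\eta=1$. Since $3\le(2+m)/m<4$, the unique maximizer is $f_v=\operatorname{sgn}(3x_1+x_2+\dots+x_5)$. ∎
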